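\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
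\newtheorem{definition}[theorem]{Definition}

\title{Spherical subgroups of $GL(m|n)$: a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The connected spherical subgroups of the complex supergroup $GL(m|n)$ are classified, for every Borel subgroup. The invariants are those of Luna, six further kinds of spherical roots subject to five axioms, and a point of a torus. As a consequence, the discrete invariants always determine the subgroup if and only if $\min(m,n)\le1$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A subgroup of a reductive group is spherical if it has an open orbit on the flag variety. Such subgroups are classified by combinatorial data. Luna proposed this classification and proved it in type $\mathsf A$ \cite{Lu}. For arbitrary groups, uniqueness is due to Losev \cite{Lo}; for existence, see \cite{BP,CF}.

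Spherical supervarieties were introduced by Sherman \cite{Sh1}. The Borel subgroups of a supergroup are not all conjugate, and sphericity depends on the one chosen. Special classes have been determined: the spherical indecomposable representations \cite{Sh2}, and the subalgebras attached to super Satake diagrams \cite{SW,AMS}. To our knowledge, no analogue of Luna's theorem was available for $GL(m|n)$, nor a list of spherical roots.

We solve this classification problem for the connected subgroups of $GL(m|n)$ and all Borel subgroups. We work with Lie superalgebras, and with a class of them, called rational, which contains the algebraic ones. To each we attach a \emph{spherical system} (Definition~\ref{def:system}). It consists of Luna's invariants for a reductive Lie algebra and of a set of new spherical roots. We denote by $\Sigma$ the set of all its spherical roots and by $T$ the diagonal torus.

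\begin{theorem*}[Theorem~\ref{main}]
Every spherical system is the system of a rational spherical subalgebra of $\gl(m|n)$. The conjugacy classes of such subalgebras with a given system are in bijection with the points of $(\C^\times)^\Sigma/T$, a torus of dimension $|\Sigma|-\operatorname{rk}\Sigma$.
\end{theorem*}

Proposition~\ref{algebraic} tells which of these subalgebras belong to subgroups. All do, apart from one configuration of three roots where a rationality condition is needed.

\begin{corollary*}[Corollary~\ref{moduli}]
Let $r=\min(m,n)$. If $r\le1$, a connected spherical subgroup is determined up to conjugacy by its system. If $r\ge2$, some systems carry a family of dimension $r^2-r$ of pairwise non-conjugate subgroups.
\end{corollary*}

The proof is by deformation theory. Moduli of spherical varieties with a contracting toric action are due to Alexeev and Brion \cite{AB}. The construction of spherical varieties from the tangent and obstruction spaces at the most degenerate point is due to Cupit-Foutou \cite{CF}. Those works deform coordinate rings and use complete reducibility, which fails here. We deform the subalgebra itself, as in \cite{Ri}, and we use Luna's theorem for the reductive part.

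The first section defines the contraction and the core of a spherical subalgebra. The second introduces spherical systems. The third describes the tangent and obstruction spaces, and the fourth proves the main results. Appendix~\ref{appA} recalls the classical theory. Appendix~\ref{appB} lists the configurations of roots which could be obstructed. Appendix~\ref{appC} contains the cohomology computations.

\subsection*{Notation}
Let $V=\C^{m|n}$ have a homogeneous basis $v_1,v_2,\dots$, and put $s_i=1$ or $-1$ according as $v_i$ is even or odd. Let $\g=\gl(V)$, with matrix units $E_{ij}$, diagonal subalgebra $\ft$ and upper triangular subalgebra $\fb$. Every Borel subalgebra is of this form. Conjugacy refers to the even group $GL(m)\times GL(n)$.

The simple roots are $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$, and $(\varepsilon_i,\varepsilon_j)=s_i\delta_{ij}$. Root vectors $e_\alpha,f_\alpha$ are normalized by $\gamma([e_\alpha,f_\alpha])=(\alpha,\gamma)$. In a local computation we renumber the basis so that it starts where the computation does. Reversing the basis and applying minus the supertranspose preserves the problem. All definitions and statements include their mirror images.

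\section{Spherical subalgebras}

A subalgebra $\h\subset\g$ is \emph{spherical} if $\h+\fb=\g$. Two conjugate spherical subalgebras are conjugate under the even Borel subgroup $B$. Indeed, if $N$ is the normalizer of one of them, there is only one open double coset $BgN$.

\subsection{Contraction}
The \emph{contraction} $\h^\circ$ of $\h$ is its limit at $0$ under a generic dominant cocharacter of $T$. It is $T$-stable and contains all negative root vectors. Hence $\h^\circ+\ft$ is block lower triangular for a decomposition $V=\bigoplus V_c$ into consecutive \emph{blocks}. Let $\fl=\bigoplus\gl(V_c)$, let $\fu$ and $\fu^-$ be the upper and lower nilradicals, and put $\fp=\fl\oplus\fu$. Then
$$\h^\circ=\s\oplus\fu^-,\qquad\textstyle\bigoplus\fsl(V_c)\subset\s\subset\fl .$$
Transversality is an open condition, so $\h\cap\fu=0$. The image of $\h\cap\fp$ in $\fl$ has limit $\s$. It therefore contains the odd part of $\fl$ and the semisimple part of $\fl_{\bar0}$, so it is $T$-stable and equals $\s$.

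Put $\fa=\fl/\s$ and $\Xi=\fa^*\subset\ft^*$. For a weight $\gamma$, let $\bar\gamma\in\fa$ be the restriction of $(\gamma,\cdot)$ to $\Xi$.

A block is \emph{pure} if it is purely even or purely odd, and \emph{mixed} otherwise. A \emph{line} is a block of dimension $1$. A \emph{plane} is a pure block of dimension $2$. A \emph{node} is a simple root joining two blocks. It is \emph{even} if it joins pure blocks of the same parity, and \emph{isotropic} if it joins lines of opposite parities. Two nodes are adjacent if they bound the same block.

The \emph{flow} of a weight at a node is its coefficient there. Its \emph{support} is the set of nodes with non-zero flow. A weight is \emph{classical} if its support consists of even nodes.

\subsection{Localization}
A set of nodes defines a Levi subalgebra $\g'\supset\fl$. The \emph{localization} of $\h$ is the image of $\h\cap(\g'+\fb)$ in $\g'$. Conversely, a spherical subalgebra of $\g'$ \emph{induces} one of $\g$, by adding the lower nilradical of $\g'$.

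The localization at the even nodes contains $\fsl(V_c)$ for every mixed block. Its quotient by these ideals is a spherical subalgebra $\fk$ of a product of general linear Lie algebras. We call $\fk$ the \emph{core} of $\h$.

\begin{definition}
A spherical subalgebra is \emph{rational} if its core is algebraic and one of its $B$-conjugates contains $\s_{\bar0}$.
\end{definition}

Algebraic spherical subalgebras are rational, by the conjugacy of Levi subgroups applied to $(\h\cap\fp)_{\bar0}$.

\section{Spherical systems}

Fix the blocks and $\Xi$. The core is classified by its \emph{Luna system}, which is recalled in Theorem~\ref{luna}. This consists of a set $\Sigma_0\subset\Xi$ of classical spherical roots, and of two \emph{colors} $\delta_\alpha^\pm\in\fa$ for each node $\alpha$ such that $\alpha$ or $2\alpha$ lies in $\Sigma_0$. A \emph{simple} element of $\Sigma_0$ is one which is a node.

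\begin{definition}\label{def:roots}
An \emph{exotic root} is an element $\sigma\in\Xi$ of one of the following kinds.
\begin{itemize}
\item A \emph{link} $\alpha_i+\alpha_j$. Here $\alpha_i,\alpha_j$ are distinct non-adjacent isotropic nodes, and $\bar\alpha_i,\bar\alpha_j$ are linearly dependent.
\item A \emph{loop} $2\alpha_i$, with $\alpha_i$ isotropic and $\bar\alpha_i=0$.
\item An \emph{arc} $\varepsilon_i-\varepsilon_j$. It joins two lines of the same parity separated by a single block, its \emph{middle}, which is not pure of that parity.
\item An \emph{orthosymplectic root} $\varepsilon_1+\varepsilon_2-2\varepsilon_3$, on a plane and an adjacent line of the other parity.
\item A \emph{quartic root} $\varepsilon_1+\varepsilon_2-\varepsilon_3-\varepsilon_4$ with $\bar\sigma=0$. The four consecutive vectors span a space of dimension $2|2$, and $s_2\ne s_3$. Each of the pairs $v_1,v_2$ and $v_3,v_4$ forms a plane or two lines.
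\item A \emph{twisted root}. It satisfies $\bar\sigma=0$ and has one of three forms:
\begin{enumerate}
\item[(a)] $\beta\pm\nu$, where $\nu$ is the positive root of a block of dimension $1|1$ and $\beta$ is an isotropic node;
\item[(b)] $\beta\pm\nu$, where $\nu$ is as in (a) and the positive root $\beta$ joins two lines of opposite parities on either side of that block, both adjacent to it;
\item[(c)] plus or minus the supertrace of a space of dimension $2|2$ made of a line and an adjacent block of dimension $3$, the sign making the flow positive.
\end{enumerate}
\end{itemize}
If $\bar\alpha_j=0$, the link $\alpha_i+\alpha_j$ is \emph{degenerate}, with \emph{target} $\alpha_j$. If $\bar\alpha_i=\bar\alpha_j=0$, it counts as two roots, one for each target.
\end{definition}

There are also classical links and arcs, supported on even nodes. Without an adjective, these words cover both cases.

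\begin{definition}\label{def:system}
A \emph{spherical system} consists of blocks, a space $\Xi$, a Luna system and a set $\Sigma_1$ of exotic roots, subject to the following axioms. We put $\Sigma=\Sigma_0\sqcup\Sigma_1$.
\begin{enumerate}
\item[(A1)] $\delta_\alpha^\pm(\sigma)\in\Z_{\le0}$ for every color and every $\sigma\in\Sigma_1$.
\item[(A2)] Let $\sigma\in\Sigma_1$ be orthosymplectic, and let $\alpha$ be the other node bounding its line. Then $\alpha$ is in the support of no arc or link of $\Sigma$. If $\alpha\in\Sigma_0$, then $\delta^+_\alpha-\delta^-_\alpha$ is a multiple of $\bar\sigma+\bar\alpha$, and $\delta^\pm_\alpha\le0$ on $\Sigma_0\setminus\{\alpha\}$.
\item[(A3)] If $\alpha_1,\alpha_2,\alpha_3$ are consecutive isotropic nodes and $\Sigma_1$ contains the arcs $\alpha_1+\alpha_2$ and $\alpha_2+\alpha_3$, then $\bar\alpha_1+\bar\alpha_3=0$.
\item[(A4)] If $\Sigma_1$ contains an arc $\alpha_1+\alpha_2$ and a link $\alpha_2+\alpha_k$, and the next node $\alpha_3$ lies in $\Sigma_0$, then each color of $\alpha_3$ takes the same value on the arc and on the link.
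\item[(A5)] The block of a twisted root of form (a) in $\Sigma_1$ is not the middle of an arc of $\Sigma_1$.
\end{enumerate}
\end{definition}

\section{Deformations of the contraction}

\subsection{The equation}
As an $\fl$-module, $\g/\h^\circ=\fa\oplus\fu$. Let $D^\bullet$ be the complex of even cochains of $\h^\circ$ with values in $\g/\h^\circ$, relative to $\s_{\bar0}$. Let $C^\bullet\subset D^\bullet$ consist of the cochains relative to $\s$, that is, of the $\s$-invariant cochains of $\fu^-$.

A subalgebra which contains $\s_{\bar0}$ and has contraction $\h^\circ$ is the graph of some $\phi\in D^1$. We call $y+\phi(y)$ the \emph{lift} of $y$. A graph is a subalgebra if and only if $\Theta(\phi)=0$, where $\Theta\colon D^1\to D^2$ is a $T$-equivariant polynomial map with linear part the differential $d$.

Write $\phi=\sum\phi_\gamma$ according to $T$-weights. These weights lie in $\Xi$. Their flows are non-negative and not all zero, and we order them by total flow. The equation in weight $\gamma$ involves only the localization at the support of $\gamma$. The even root vectors of $\fu$ with weight in $\Xi$ generate the \emph{gauge group}.

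We use two standard facts. If two solutions agree in smaller weights, their difference in weight $\gamma$ is a cocycle, which a gauge transformation removes if it is a coboundary. And the obstruction to continuing a solution to weight $\gamma$ is a gauge invariant class in $H^2_\gamma$.

\subsection{Tangent space}
To each exotic root $\sigma$ we attach a linear \emph{coordinate} $t_\sigma$ of $\phi_\sigma$.
\begin{itemize}
\item For a link or a loop $\alpha_i+\alpha_j$, it is the coefficient $t_{ij}$ of $e_j$ in $\phi(f_i)$. We take $\alpha_j$ to be the target if there is one.
\item For an arc from $\ell$ to $\ell'$ with middle $V_c$, let $\xi$ span $\Hom(\ell',\ell)$. Then $\phi_\sigma(y)=a\,y\xi$ on $\Hom(\ell,V_c)$ and $\phi_\sigma(y)=b\,\xi y$ on $\Hom(V_c,\ell')$. We put $t_\sigma=a+b$.
\item For an orthosymplectic root, $\phi_\sigma(y)=t_\sigma y^*$. The adjoint is taken for fixed non-degenerate forms on the plane (skew) and on the line.
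\item For a quartic root, it is the coefficient of $E_{14}$ in $\phi(E_{32})$.
\item For a twisted root, it is the restriction of $\phi_\sigma$ to $\fl_{\bar1}$, which ranges over a space of dimension $1$.
\end{itemize}

\begin{proposition}\label{tangent}
Let $\gamma$ be a weight which is not classical. Then $H^1(D)_\gamma=0$ unless $\gamma$ is an exotic root. In that case the coordinates of weight $\gamma$ are injective on $H^1(D)_\gamma$. If $\gamma$ is not twisted, they take arbitrary values on the cocycles of $C^1$.
\end{proposition}

This is proved in Appendix~\ref{appC}.

\subsection{Toric action and normal forms}
For each Luna system, fix a solution $\phi^{\rm cl}$ as in Theorem~\ref{luna}(iv). A rational spherical subalgebra $\h$ is conjugate to a solution whose classical part is $\phi^{\rm cl}$. Let $\Sigma_1$ be the set of exotic roots whose coordinates are then non-zero.

\begin{proposition}\label{unique}
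Two solutions with classical part $\phi^{\rm cl}$ are conjugate if and only if their coordinates differ by an element of $T$ on which $\Sigma_0$ is trivial. Each of them is gauge equivalent to one whose weights lie in $\N\Sigma$.
\end{proposition}

\begin{proof}
A gauge transformation of non-classical weight $\beta$ affects $\phi_\sigma$ only if the flows of $\beta$ are at most those of $\sigma$. Then either $\sigma=\beta$ is an arc, and $a+b$ is unchanged, or $\sigma$ is quartic and $(\sigma,\beta)\ne0$. The second case contradicts $\beta\in\Xi$. So these transformations preserve the coordinates.

A conjugating element may be taken in the product of $T$ and the gauge group. By Theorem~\ref{luna}(iv), its toric part is killed by $\Sigma_0$ and its gauge part has no classical component. This gives one implication. The other follows from Proposition~\ref{tangent} by induction on the weight. Likewise, a component of minimal weight outside $\N\Sigma$ is a cocycle with zero coordinates, and can be removed.
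\end{proof}

\subsection{Obstruction space}
Suppose that $\Sigma$ has no twisted root. We record a weight by its sequence of flows, with ``$+$'' between the components of its support. A block is a \emph{plateau} of $\gamma$ if $\gamma$ vanishes on it and has positive flow on both sides.

\begin{proposition}\label{obstruction}
Let $\gamma\in\N\Sigma$ and $H^2(C)_\gamma\ne0$. If the support of $\gamma$ is connected, its flows are, up to reversal, among
\begin{equation}\label{list}
\begin{gathered}
1,\ 2,\ 12,\ 121;\qquad 11,\ 112,\ 1121;\qquad 22,\ 122,\ 1221;\\
3,\ 13,\ 23,\ 123,\ 131,\ 132,\ 232,\ 1231,\ 1232,\ 12321,\ 212,\ 1212,\ 12121 .
\end{gathered}
\end{equation}
For $22$, $122$ and $1221$, the plateau is a line. If the support is not connected, the flows are $1+w$ with $w$ among $1$, $1+1$, $11$, $2$, $12$, $121$.
\end{proposition}

This is proved in Appendix~\ref{appC} as well.

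\section{Construction and classification}

\subsection{Three computations}

\subsubsection{Planes}\label{planes}
Let $P$ be a plane with skew form $\omega$, and let $W$ be a pure space of the other parity. The odd part of $\gl(P\oplus W)$ is $P\otimes(W\oplus W^*)$. For $X\in\gl(W)$, put $\hat X=X+\frac12(\tr X)1_P$. Modulo $\fsl(P)$,
$$[p\otimes(w,\xi),\,p'\otimes(w',\xi')]=\omega(p,p')\,(w\otimes\xi'-w'\otimes\xi)^\wedge .$$
Up to the addition of a scalar, $\hat X$ acts on $W\oplus W^*$ by
\begin{equation}\label{action}
(w,\xi)\mapsto(Xw,\ (\tr X)\xi-\xi X).
\end{equation}
For a bilinear form $b$ on $W$, put $Y_b=\{(w,b(w,\cdot))\}$. The brackets of $P\otimes Y_b$ are given by $X_{w,w'}=w'\otimes b(w,\cdot)-w\otimes b(w',\cdot)$. By \eqref{action}, these preserve $Y_b$ if and only if $(b-b^t)\wedge b(\cdot,v)=0$ for all $v$. Equivalently:
\begin{equation}\label{forms}
b\text{ is symmetric, or comes from a quotient of }W\text{ of dimension }2 .
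\end{equation}
For a basis $w_i$ of $W$, let $\pi_i\in\fa$ be the class of $(w_i\otimes w_i^*)^\wedge$.

\subsubsection{Serre relations}\label{serre}
The negative nilradical of $\g$ has the following defining relations \cite{Zh}:
\begin{itemize}
\item $[f_i,f_j]=0$ if $|i-j|>1$, or if $i=j$ and $\alpha_i$ is odd;
\item $[f_i,[f_i,f_{i\pm1}]]=0$ if $\alpha_i$ is even;
\item $[[f_{i-1},f_i],[f_i,f_{i+1}]]=0$ if $\alpha_i$ is odd.
\end{itemize}
Suppose that all blocks are lines. Let $F_i\in E_{i+1,i}+\fb$ be homogeneous $\s$-eigenvectors which satisfy these relations modulo $\s$ and shorter brackets. Filtering by the length of brackets shows that they generate, with $\s$, a subalgebra with contraction $\h^\circ$.

We need three instances. In the first two, $A=[F_1,F_2]$.

\smallskip\noindent(S1) Let $\alpha_1,\alpha_2,\alpha_3$ be isotropic, let $I=E_{11}+\dots+E_{44}$, and put
$$F_1=E_{21}+tE_{34},\quad F_2=E_{32}+xE_{12}+yE_{34}+zE_{14},\quad F_3=E_{43}+tE_{12}.$$
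Then $F_i^2=0$ and $[F_1,F_3]=tI$. With $A'=[F_2,F_3]$,
$$[A,A']+yA+xA'=xyI-z(E_{11}-E_{22}-E_{33}+E_{44})+2z(xE_{13}+yE_{24}).$$

\smallskip\noindent(S2) Let $\alpha_1,\alpha_2$ be isotropic and $\alpha_3$ even. Let $\alpha_k$ be an isotropic node adjacent to none of them, with $\bar\alpha_k=0$. Take $\delta\in\ft$ with $\delta(\alpha_1+\alpha_2)=0$, and put
$$F_1=E_{21},\quad F_2=E_{32}+xE_{12}+te_k,\quad F_3=E_{43}+\delta,\quad F_k=f_k .$$
Modulo $F_2$, the bracket $[F_3,F_2]$ is $A'=E_{42}+t\,\delta(\alpha_2+\alpha_k)e_k$, and
$$[A,A']+xA'=xt\,\delta(\alpha_2+\alpha_k)\,e_k .$$
All relations hold if $\delta(\alpha_2+\alpha_k)=0$.

\smallskip\noindent(S3) Let $\alpha_1,\dots,\alpha_4$ be isotropic with $\bar\alpha_2=\bar\alpha_3=0$, and let $\alpha_5$ be even. Take $\delta\in\ft$ killing $\alpha_1+\alpha_3$ and $\alpha_2+\alpha_4$. All relations hold for
\begin{gather*}
F_1=E_{21}+xE_{34}-xyE_{25},\quad F_2=E_{32},\quad F_3=E_{43},\\
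F_4=E_{54}+yE_{23},\quad F_5=E_{65}+\delta .
\end{gather*}

\subsubsection{Nests}\label{nests}
A \emph{nest} is a set of roots on consecutive blocks $\ell_r,\dots,\ell_1,V_c,\ell_1',\dots,\ell_r'$, where the $\ell_j,\ell'_j$ are lines and $V_c$ may be absent. It consists of the links joining the nodes $(\ell_{j+1},\ell_j)$ and $(\ell_j',\ell'_{j+1})$, and of a \emph{center} between $\ell_1$ and $\ell_1'$. The center is an arc, a loop, or a classical root $\alpha$ or $2\alpha$.

Let $J^-$ map each $\ell_j$ isomorphically to $\ell_j'$, and let $J^+$ map it back. Put $J=J^++J^-+1_{V_c}$. This operator is homogeneous, because the two nodes of a link have the same parity. Let $\fc$ consist of the $x$ which supercommute with $J$ and satisfy $\str x=0$, and also $\str(Jx)=0$ if $V_c\ne0$.

Evaluating the linear relation of each link on the next inner root fixes its coefficients. The resulting relations say that $\fc\cap\fl\subset\s$. Hence $\s+\fc$ is a subalgebra with contraction $\h^\circ$. Its roots are those of the nest, if the center is not simple.

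For a simple center $\alpha$, both colors vanish on all links but the innermost. On that one their values are $(-1,-1)$ or $(0,-2)$. In the first case, take
$$\s+\{x+\tfrac12\str(Jx)(\delta^+_\alpha-\delta_\alpha^-):x\in\fc\}.$$
In the second, let $\delta$ be the color which vanishes on all links. Define $\fc$ with $J^-$ in place of $J$, and take
\begin{equation}\label{nest2}
\s+\{x+\str(J^+x)\,\delta:x\in\fc\}.
\end{equation}
Both are subalgebras. Indeed, the linear forms used are characters of $\fc$, the difference $\delta_\alpha^+-\delta_\alpha^-$ commutes with $J$ in the first case, and $[\delta,J^\pm]=\pm J^\pm$ in the second. If $\delta$ is also a color of a distant simple root $\beta$, we may add $\C(f_\beta+\delta)$ to \eqref{nest2}.

\subsection{The system of a spherical subalgebra}

\begin{proposition}\label{necessary}
The invariants of a rational spherical subalgebra satisfy {\rm(A1)--(A5)}.
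\end{proposition}

\begin{proof}
Take $\phi$ with weights in $\N\Sigma$.

\emph{Second part of} (A2). Let $P$ be the plane, and let $w_1,w_2$ span the lines joined by $\alpha$. The localization has odd part $P\otimes Y_b$ with $b(w_1,w_1)\ne0$. Conjugate it so that its even part is $\s+\C(f_\alpha+\delta_\alpha^+)$. Since it contains $\hat X_{w_1,w_2}$, we get
\begin{equation}\label{pq}
\delta_\alpha^+=p\pi_1-q\pi_2,\qquad\delta_\alpha^-=q\pi_1-p\pi_2,\qquad p+q=1 .
\end{equation}
As $\pi_1+\pi_2=\pm(\bar\sigma+\bar\alpha)$, this is the first claim.

If a color of $\alpha$ is positive on another root of $\Sigma_0$, then that root is simple by (L1), and it is the next node $\beta$ by \eqref{pq}. Then $\{p,q\}=\{2,-1\}$. Include the third line in $W$. The form $b$ is non-degenerate and not symmetric on $\langle w_1,w_2\rangle$, so by \eqref{forms} it has a kernel $\C w$. The even part stabilizes $\C w$ and contains $w\otimes w^\perp$. It is therefore induced, and $\beta\notin\Sigma_0$, a contradiction.

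(A1). Let $\delta$ be a color of $\alpha$. First let $\sigma$ be indecomposable in $\N\Sigma$. If $2\alpha\in\Sigma_0$ and $\alpha$ is in the support of $\sigma$, then $\sigma$ is quartic and $\delta(\sigma)=\frac12\alpha^\vee(\sigma)=0$.

Otherwise, $\sigma$ is the lowest element of $(\sigma+\Z\alpha)\cap\N\Sigma$, and no element of this set is a sum of two elements of $\N\Sigma\setminus\N\alpha$. Conjugate so that $F=f_\alpha+\delta$ lies in the localization at $\alpha$. Let $\mathfrak r^\pm$ be spanned by the root vectors of $\fu$, respectively $\fu^-$, other than $e_\alpha,f_\alpha$. The sum of the $\phi_{\sigma+j\alpha}$ defines an element $\sum w_j$ of
$$\Hom(\fl_{\bar1}\oplus\mathfrak r^-,\mathfrak r^+)/\operatorname{ad}\mathfrak r^+ ,$$
with $w_0\ne0$. The equation $\Theta(\phi)(f_\alpha,\cdot)=0$ says that $F$ kills it. The top non-zero term gives $\delta(\sigma+j\alpha)=0$, that is, $\delta(\sigma)=-j$.

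Now let $\sigma$ be decomposable. It is not the sum of an orthosymplectic root and a simple root, since \eqref{pq} and $\bar\sigma=0$ would make the two colors of the latter equal. So $\sigma$ is a link, a loop or a quartic root, and its summands are loops, links and twisted roots, all orthogonal to $\alpha$. Both colors are non-positive on each summand and their sum vanishes there. Hence $\delta(\sigma)=0$.

In each remaining case, the weight under consideration has a single decomposition in $\Sigma$. We may therefore compute with the corresponding components alone.

\emph{First part of} (A2). A classical link through $\alpha$ contradicts (L3). Let $\sigma'$ be an arc or an exotic link through $\alpha$. In the second case the other node is its target, being orthogonal to $\sigma$. So in both cases we may assume that $\phi_{\sigma'}$ vanishes on the root space of the other node of $\sigma'$.

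Let $\ell$ be the line of $\sigma$, let $y,y'\in\Hom(P,\ell)$, and let $z$ map $\ell$ to the next block. A term $\phi_{\sigma+\sigma'}(y)$ can exist only for an arc. It vanishes because $y$ commutes with the root space of the second node of the arc. With $t_\sigma=1$ we find
$$[y+y^*,[y'+y'^*,z+\phi_{\sigma'}(z)]]=\pm\omega(y,y')\,z .$$
Hence $\phi_{\sigma'}(z)=0$, a contradiction.

(A3). By (S1), $xyI-z(E_{11}-E_{22}-E_{33}+E_{44})\in\s$. Evaluating $\alpha_1+\alpha_2\in\Xi$ on it gives $z=0$. So $I\in\s$, as required.

(A4). The linear relation of the link, evaluated on the arc and on $\alpha_3$, shows that $\alpha_k$ is its target and is not adjacent to $\alpha_1,\alpha_2,\alpha_3$. By (A1), one color of $\alpha_3$ vanishes on the arc. By (S2), it vanishes on the link.

(A5). Let the block be $\langle v_2,v_3\rangle$. To first order in the arc, the lifts of $E_{21}$ and $E_{43}$ are $E_{21}$ and $E_{43}+tE_{13}$. Their bracket is $tE_{23}$, so the twisted component vanishes on $E_{23}$. In the same way it vanishes on $E_{32}$, a contradiction.
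\end{proof}

\subsection{The subalgebras attached to a system}

\begin{proposition}\label{exist}
Let a spherical system without twisted roots be given. There is a solution $\phi=\sum_\mu\phi_\mu t^\mu$, polynomial in variables $t_\sigma$ $(\sigma\in\Sigma)$, such that each $\phi_\mu\in C^1$ has the weight of the monomial $\mu$. Its classical part is the family of Theorem~\ref{luna}{\rm(iv)}, and its exotic coordinates are the $t_\sigma$.
\end{proposition}

\begin{proof}
We construct $\phi_\mu$ by induction on the degree of $\mu$, for all systems at once. Monomials in $\Sigma_0$ are given by Theorem~\ref{luna}, and exotic monomials of degree $1$ by Proposition~\ref{tangent}.

Consider any other monomial. Its weight is an exotic root only if it is the product of a loop $2\alpha_2$ and the link $\alpha_1+\alpha_3$. Indeed, the other decompositions of a quartic root are excluded by $\bar\sigma=0$, by $\bar\alpha_2=0$ and by (A2). For this one product we normalize $\phi_\mu$ to have coordinate zero. In all other cases $\phi_\mu$ is unique up to gauge, if it exists.

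A \emph{model} for $\mu$ is a solution of the same problem, localized at the support of $\mu$ and taken modulo the monomials which do not divide $\mu$. By this uniqueness and Theorem~\ref{luna}, a model agrees with our solution on the proper divisors of $\mu$, up to gauge. So its existence makes the obstruction vanish. The exceptional product is a proper divisor only in case (1) below, where the model is built from our own solution. When the factors of $\mu$ are linearly independent, any subalgebra having exactly these roots gives a model, through the action of $T$.

By Proposition~\ref{obstruction}, it is enough to give a model in each case of Proposition~\ref{cases}.

(1) Add $\C(f_\alpha+\delta_\alpha^+)$ to the solution already found for $\mu/\alpha$. The color normalizes that solution. The character $\alpha$ vanishes on it, since it vanishes on $\s$ and on the colors occurring in the lifts of the generators.

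(2) The odd part of $\fu^-$ consists of $2\times2$ matrices $y$. Let $\adj y$ be the adjugate matrix, placed in the opposite corner. The map $\adj$ is $SL_2\times SL_2$-equivariant and has weight $\sigma$, so it is $\fk$-equivariant by (A1). Moreover $(y+\adj y)^2=(\det y)I\in\s$. Take $\fk\oplus\{y+\adj y\}$.

(3) Take $\s+\mathfrak{osp}$, for the orthogonal sum of the forms on the planes and lines.

(4) We use \ref{planes}; let $w_1$ span the line of $\sigma$. If $\alpha$ is a factor, (A2) gives \eqref{pq}. If $\sigma$ and $\alpha$ are the only factors, take
$$b(w_1,w_1)=1,\quad b(w_1,w_2)=-q,\quad b(w_2,w_1)=-p,\quad b(w_2,w_2)=0 .$$
Then $\hat X_{w_1,w_2}=w_2\otimes w_1^*+\delta_\alpha^+$, and $\fk\oplus P\otimes Y_b$ is a subalgebra by \eqref{forms}.

Suppose that $\alpha$ occurs together with further factors. Then the arc or the next simple root is one of them, and the colors of $\alpha$ take the values $-p,-q$ on it. By (A1) and (A2) we may assume $p=1$ and $q=0$. Let $\fk'$ be the core for the classical factors other than $\alpha$. By (A2) and Lemma~\ref{invariant}, it fixes a tensor $w_1\otimes\xi$ with $\xi=w_2^*+\cdots$. Put $\zeta=w_1^*-\xi$. The subalgebra
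$$\fk'\oplus\{(w\otimes w_1^*)^\wedge:\zeta(w)=0\}$$
is algebraic and has the Luna system of $\fk$, so we may take it for $\fk$.

Let $b=\zeta\otimes w_1^*$. The $X_{w,w'}$ span the second summand above, and they preserve $Y_b$ by \eqref{forms}. So does $\fk'$, by (A1). Hence $\fk\oplus P\otimes Y_b$ is a subalgebra. If $\alpha$ is not a factor, the same holds with $\xi=0$.

If the arc is a factor, let $w_0$ span the line before $P$, and put $\eta=w_0^*+\zeta$. Add $P\otimes\eta$ and the elements $(w\otimes\eta)^\wedge$ with $w\in W$. By (A1), $\fk$ preserves $\C\eta$. By \eqref{action}, $(w\otimes\eta)^\wedge$ sends $(w',\zeta(w')w_1^*)$ to $\zeta(w')\,(w,\zeta(w)w_1^*)$ modulo $\eta$. So we again have a subalgebra.

(5) Use \ref{nests}.

(6) Here $V=\ell\oplus V_c\oplus W$. By (A1) and Lemma~\ref{invariant}, $\fk$ fixes some $\xi\in\Hom(W,\ell)$ whose lowest weight is the arc. Define $\tau(y)=0$ on $\Hom(\ell,V_c)$ and $\tau(y)=\xi y$ on $\Hom(V_c,W)$. On $\Hom(\ell,W)$, let $\tau(y)$ be $\xi y$ plus an element of $\gl(V_c)$ which makes the supertrace zero. Then $\tau$ is an invariant cocycle of the induced subalgebra. Since $\mu$ is linear in the arc, this first order deformation is a model.

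(7) Keep only the factors of $\mu$. Replace the middle line by a plane of the same parity, and transport $\Xi$ by identifying the supertraces of the two blocks. For the new system, $\mu$ is unobstructed by Proposition~\ref{obstruction}. All weights vanish on the plane, so its solution restricts to the original $\gl(V)$.

(8) Let $\alpha_k$ be the target, and let the other node of the link join $\ell$ to the first line of $W$. By (A1) and Lemma~\ref{invariant}, there is a $\fk$-equivariant map $y\mapsto\chi(y)e_k$ on $\Hom(\ell,W)$ whose lowest weight is the link. Take $\fk\oplus\C f_k\oplus\{y+\chi(y)e_k\}$.

(9) Use (S1) with $z=0$, (S2) or (S3). Omit the last generator if the simple root is not a factor. The required color $\delta$ exists by (A1) and (A4).
\end{proof}

\begin{proposition}\label{twisted}
Every spherical system, with arbitrary non-zero values of its exotic coordinates, belongs to a rational spherical subalgebra.
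\end{proposition}

\begin{proof}
Suppose first that all twisted roots have form (a), and let $V_c$ be one of their blocks. By (A5), no root has flow at the nodes bounding $V_c$. Replace $V_c$ by four lines of alternating parities, with outer nodes $\alpha',\alpha''$. Identify $\nu$ with $\alpha'$, add $\alpha'+\alpha''$ to $\Xi$, and let all colors vanish on it. Replace $\beta+\nu$ and $\beta-\nu$ by the links $\beta+\alpha'$ and $\beta+\alpha''$ with target $\beta$. Doing so for each such block gives a system to which Proposition~\ref{exist} applies.

Localize its solution away from the nodes adjacent to $\alpha',\alpha''$. The lifts of the generators have no component along $e_{\alpha'}$ or $e_{\alpha''}$, and they are killed by $\alpha'+\alpha''$. So the projection to $\gl(1|1)^2$ lies in $\ker(\alpha'+\alpha'')\oplus\C f_{\alpha'}\oplus\C f_{\alpha''}$. The two central elements lie in $\s$. The quotient by them is $\mathfrak{pgl}(V_c)$, with $f_{\alpha'}\mapsto f_\nu$ and $f_{\alpha''}\mapsto e_\nu$. Pulling back to $\gl(V_c)$ and inducing gives the required subalgebra.

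Now let $\sigma$ have form (b) or (c). Since $\bar\sigma=0$, every root has equal flows at the two nodes bounding the $2|2$-dimensional space of $\sigma$. In case (c) these flows are zero, and we call this space $U$. In case (b) they can be non-zero only for the link joining the two nodes. Repeating the argument with the linear relation of each link, we obtain a maximal chain of nested links around $\sigma$; let $U$ be the space it spans.

In both cases no root has flow at the nodes bounding $U$. The only roots with flow inside $U$ are these links and the twisted roots of form (b) or (c). Delete them for every such $U$, realize the remaining system, and localize away from the nodes inside and bounding $U$. The deleted roots are characters of this localization. They vanish on it, since all colors vanish on them.

In case (c), let $\fc$ be the image of $(\fl+\fu^-)\cap\fsl(U)$ under $1+t\adj$, where $\adj$ is the derivation of $\mathfrak{psl}(2|2)$ of weight $\sigma$. Replace $\fsl(V_c)$ by $\fc$ in the localization.

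In case (b), we may assume that $\beta-\nu\in\Sigma$, after exchanging the two basis vectors of $V_c$. Define odd operators $J^\pm$ on $U$ as in \ref{nests}, with these two vectors as the innermost pair. Let $\mathfrak z$ be the supercentralizer of $J^-+aJ^+$ in $\gl(U)$, and put
$$\fc=\mathfrak z\oplus\C J^+,\qquad\fc'=\{x\in\mathfrak z:\str(J^+x)=0\}.$$
Then $\fc$ is a subalgebra, $[\fc,\fc]\subset\fc'$ and $\fc\cap\ft\subset\s$. The lifts of $e_\nu$ and $f_\nu$ in $\fc$ are $e_\nu+e_\beta+\cdots$ and $f_\nu\pm a\,e_\beta+\cdots$, and they form a basis of $\fc/\fc'$. In the localization, substitute these lifts for $e_\nu,f_\nu$, and add $\fc'$.

In both cases the result is a subalgebra, which we induce to $\g$. Its new coordinates are arbitrary, by the choice of $t$ or $a$ and by conjugating $\fc$ by diagonal matrices.
\end{proof}

\begin{theorem}\label{main}
The conjugacy classes of rational spherical subalgebras of $\gl(m|n)$ are in bijection with the pairs formed by a spherical system and a point of $(\C^\times)^\Sigma/T$.
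\end{theorem}

\begin{proof}
By Propositions~\ref{unique}, \ref{necessary} and \ref{twisted}, the classes with a given system form the quotient of $(\C^\times)^{\Sigma_1}$ by the kernel of $\Sigma_0$ in $T$. Since $\Sigma_0$ is linearly independent, this quotient is $(\C^\times)^\Sigma/T$.
\end{proof}

\subsection{Subgroups}
Connected subgroups of $GL(m|n)$ correspond to subalgebras with algebraic even part. Call a \emph{triangle} a subset of $\Sigma$ consisting of an arc whose middle is a plane $P$, together with both orthosymplectic roots on $P$.

\begin{proposition}\label{algebraic}
A rational spherical subalgebra is algebraic if and only if every triangle satisfies one of two conditions: the identity $I$ of its $2|2$-dimensional space lies in $\s$, or $1-4pq/x^2$ is the square of a non-zero rational number. Here $x,p,q$ are its coordinates, normalized as in \eqref{triangle}.
\end{proposition}

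\begin{proof}
The algebraic hull of $\h_{\bar0}$ normalizes $\h_{\bar0}$, so it meets $\fu$ trivially. Moreover $\h_{\bar0}$ is generated by its intersections with the minimal parabolic subalgebras of $\g_{\bar0}$. It is therefore algebraic if and only if its localizations at the simple roots $\beta$ of $\g_{\bar0}$ are.

For $\beta$ not a root of $\fl$, this localization is $(\s\cap\ft)+\C(f_\beta+a+ce_\beta)$ with $a\in\fa$. It is algebraic if $a=0$, or if $\beta$ is an even node. Otherwise $\beta\in\N\Sigma$ joins two lines separated by vectors of the other parity. By the linear relations of links, $\beta$ is then an arc or the sum of the roots of a nest. The localization at its support is one of the algebraic subalgebras of \ref{nests}, unless $\beta$ is an exotic arc over a plane.

In that last case, by \ref{planes}, the odd part is
\begin{equation}\label{triangle}
P\otimes\langle(pw_0,\ w_0^*+xw_1^*),\ (w_1,\ qw_1^*)\rangle .
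\end{equation}
The even part is $\s+\C\hat X$ with $X=\left(\begin{smallmatrix}0&-pq\\1&x\end{smallmatrix}\right)$. Now $\hat X$ is the sum of $\frac x2I$ and of an element of $\fsl_2$ with eigenvalues $\pm\frac12\sqrt{x^2-4pq}$. The criterion follows, and it is automatic if $xpq=0$.
\end{proof}

\begin{corollary}\label{moduli}
Let $r=\min(m,n)$. If $r\le1$, connected spherical subgroups of $GL(m|n)$ with the same system are conjugate. If $r\ge2$, then for a suitable Borel subgroup there is a family of dimension $r^2-r$ of pairwise non-conjugate connected spherical subgroups with the same system and the same even part.
\end{corollary}

\begin{proof}
Suppose there is only one odd basis vector. Then $\Sigma_1$ is a single arc, or has at most one loop or orthosymplectic root on each side of that vector. So $\Sigma$ is linearly independent.

For $r\ge2$, let the first $2r$ parities alternate and let all blocks be lines. Let $\Xi$ be spanned by $\alpha_1,\alpha_3,\dots,\alpha_{2r-1}$, so that $\bar\alpha_i=0$ for these nodes. Let $\Sigma$ consist of all $r^2$ loops and links on them. The axioms are empty, $\operatorname{rk}\Sigma=r$, and the even part is always $\h^\circ_{\bar0}$.
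\end{proof}

\appendix

\section{The classical theory}\label{appA}

Let $M$ be a product of general linear groups, and let $\fk$ be an algebraic spherical subalgebra of its Lie algebra. Let $\Sigma_0$ be the set of spherical roots of $M/N_M(\fk)$. The next statement is Luna's classification \cite{Lu}, expressed for Lie algebras by means of the description of normalizers in \cite{Kn} and \cite[Theorem~2]{Lo}. Part (iv) is the local structure theorem, applied to the family of isotropy subalgebras over a toroidal embedding; see \cite{Br} and \cite[\S\S29--30]{Ti}.

\begin{theorem}\label{luna}
{\rm(i)} The set $\Sigma_0\subset\Xi$ is linearly independent. Each element is a node $\alpha$ between lines, the double $2\alpha$ of such a node, a link (the sum of two non-adjacent such nodes), an arc, or $\alpha_1+2\alpha_2+\alpha_3$ on two adjacent planes.

{\rm(ii)} If $\alpha$ or $2\alpha$ lies in $\Sigma_0$, the localization at $\alpha$ is $B$-conjugate to $\s+\C(f_\alpha+\delta_\alpha^\pm)$, for either sign. The colors are rational, with $\delta_\alpha^\pm(\alpha)=1$ and $\delta_\alpha^++\delta_\alpha^-=\alpha^\vee$. They are distinct if and only if $\alpha\in\Sigma_0$. For $\sigma\in\Sigma_0$:
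\begin{enumerate}
\item[(L1)] if $\alpha\in\Sigma_0$, then $\delta^\pm_\alpha(\sigma)\in\Z_{\le1}$, and the value $1$ occurs only if $\sigma$ is simple and shares that color;
\item[(L2)] if $2\alpha\in\Sigma_0$ and $\sigma\ne2\alpha$, then $\alpha^\vee(\sigma)\in2\Z_{\le0}$;
\item[(L3)] if $\sigma=\alpha+\beta$ is a link, then $\alpha^\vee=\beta^\vee$ on $\Xi$.
\end{enumerate}

{\rm(iii)} The blocks, the rational subspace $\Xi$, the set $\Sigma_0$ and the colors determine $\fk$ up to conjugacy. All data with the properties above occur.

{\rm(iv)} There is a solution $\sum\phi_\mu t^\mu$, polynomial in variables indexed by $\Sigma_0$, with $\phi_\mu$ of the weight of $\mu$, whose value $\phi^{\rm cl}$ at $t=1$ is conjugate to $\fk$. Setting variables equal to $0$ deletes the corresponding roots from the system. The stabilizer of $\phi^{\rm cl}$ in the product of $T$ and the gauge group is the kernel of $\Sigma_0$ in $T$.
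\end{theorem}

\begin{lemma}\label{invariant}
Let a simple $M$-module have lowest weight $\sigma\in\Xi$, with $\delta_\alpha^\pm(\sigma)\in\Z_{\le0}$ for all colors. Then it contains a $\fk$-fixed vector with non-zero lowest component. For $\fk$ as in {\rm(iv)}, the weights of this vector lie in $\sigma+\N\Sigma_0$.
\end{lemma}

\begin{proof}
Let $K$ be the connected group of $\fk$. The hypothesis says that $-\sigma$ pairs to a non-negative integer with every $B$-stable prime divisor of $M/K$. The corresponding product of their equations in $\C[M]$, times a character of $M$, is a $K$-invariant $B$-eigenfunction of weight $-\sigma$. This gives the vector. A component of minimal weight outside $\sigma+\N\Sigma_0$ would be a second lowest weight vector.
\end{proof}

\section{Combinatorics of the obstructions}\label{appB}

\begin{proposition}\label{cases}
Let $\Sigma$ have no twisted root. Let $\mu$ be a monomial of degree at least $2$ with an exotic factor, whose weight is as in Proposition~\ref{obstruction}. Then one of the following holds.
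\begin{enumerate}
\item $\mu=\alpha\mu'$, where $\alpha$ is simple and isolated in the support, and its colors vanish on the factors of $\mu'$.
\item $\mu$ is a quartic root times classical factors $\alpha$ or $2\alpha$, with $\alpha$ in its support.
\item $\mu$ is an orthosymplectic root times an orthosymplectic root or a classical $2\alpha$, on the other side of its line.
\item $\mu$ is the product of an orthosymplectic root $\sigma$, possibly the arc over its plane, and possibly classical roots beyond its line. If the latter occur, the node $\alpha$ next to $\sigma$ is one of them.
\item The factors form a nest, possibly with a distant simple root which shares a color with the center.
\item $\mu$ is an exotic arc times classical roots on one side of it.
\item $\mu$ is divisible by the square of an exotic arc, whose middle is a line on which all factors vanish.
\item $\mu$ is a degenerate link with isolated target, times classical roots on one side of its other node.
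\item The factors are among the roots appearing in one of {\rm(S1)}, {\rm(S2)}, {\rm(S3)}, namely:
\begin{itemize}
\item $\alpha_1+\alpha_2$, $\alpha_2+\alpha_3$, $\alpha_1+\alpha_3$, with $\bar\alpha_1+\bar\alpha_3=0$;
\item $\alpha_1+\alpha_2$, $\alpha_2+\alpha_k$, $\alpha_3$, with $\bar\alpha_k=0$;
\item $\alpha_1+\alpha_3$, $\alpha_2+\alpha_4$, $\alpha_5$, with $\bar\alpha_2=\bar\alpha_3=0$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
Number the nodes consecutively. Write $n_i$ for flows and $(i,j)$ for a link. A root \emph{covers} the nodes of its support. We use three facts.
\begin{enumerate}
\item[(B1)] If $i$ is isotropic, then $(\alpha_i,\cdot)=\pm(n_{i+1}-n_{i-1})$. So a root which covers a neighbor of $i$ and is orthogonal to $\alpha_i$ is quartic or is $(i-1,i+1)$.
\item[(B2)] The two nodes of a classical or non-degenerate link are orthogonal to the same elements of $\Xi$.
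\item[(B3)] If $(1,3)$ and $(2,4)$ lie in $\Sigma$, both are exotic and $\bar\alpha_2=\bar\alpha_3=0$. To see this, evaluate the linear relation of each link on the other.
\end{enumerate}

\emph{Disconnected support.} Suppose that an isolated node $\alpha$ is a factor. By (A1) and (L1), we are in case (1) unless $\alpha$ shares a color with a simple factor $\beta$. The component of $\beta$ then has flows $12$ or $121$. By (A2) and (B1), $\beta$ is not next to an orthosymplectic root or a loop. So the other factors are $(1,3)$ and $\beta^2$, which is case (5).

Otherwise an isolated node $k$ belongs to a link $(i,k)$. Some other factor is not orthogonal to $\alpha_i$, so by (B2) the link is exotic with target $k$. The component of $i$ has flows $11$, $12$ or $121$.

If $n_i=1$, the remaining flows, read away from $i$, are $1$, $2$ or $21$. A loop there is excluded by (B1), and an orthosymplectic root by (A2). An exotic arc would leave an isotropic node which cannot be covered. This is case (8). If $n_i=2$, the second factor covering $i$ is an arc, and we are in the second instance of (9).

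From now on the support is connected. In each step we assume that the previous kinds of factors are absent.

\emph{A quartic factor.} Let $2$ be its central node, and let $0,4$ be the nodes bounding its four vectors. The condition $\bar\sigma=0$ says that every root satisfies $n_0=n_4$ if $s_1=s_2$, and $n_0-n_4=2(n_1-n_3)$ otherwise. No arc through node $2$ satisfies it, nor do $(0,2)$ and $(2,4)$. Hence $n_2=2$ for $\mu$. In \eqref{list}, the condition then leaves only $122$ and $123$ on four lines with $s_1=s_2$, and $22$ and $23$ after a plane. This is case (2).

\emph{An orthosymplectic factor.} Let its plane be on the left. The flows on the two sides of a plane differ by an even number, and a plane is not a plateau of flow $2$. So the flows begin with $2$ at the plane, or with $13$ across it. In the second case the arc over the plane is a factor.

By (A2), the next node $\alpha$ can be covered only by an orthosymplectic root, by $2\alpha$, or by $\alpha$. In the first two cases, the axioms (A1), (A2), (L2) and the list \eqref{list} leave only the flows $22$. This is case (3).

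In the third case at most two nodes follow $\alpha$. A loop there is excluded by (B1), and an exotic arc would leave an isotropic node uncovered. Suppose there is a second orthosymplectic root $\sigma'$. Then $\delta_\alpha^+-\delta_\alpha^-$ is a multiple of both $\bar\sigma+\bar\alpha$ and $\bar\sigma'+\bar\alpha$. Only the first of these vanishes on $\sigma$, so $\delta^+_\alpha=\delta^-_\alpha$, which is false. We are in case (4), as we are when $\alpha$ is not covered.

\emph{A loop, at node $2$.} By (B1), nodes $1$ and $3$ are covered only by $(1,3)$, which must be a factor. Its linear relation, evaluated on the loop, gives $\bar\alpha_1+\bar\alpha_3=0$. So every factor has $n_0=n_4$, and no further factor covers node $2$. The flows are $121$, which is case (5).

\emph{A degenerate link, with target $k$.} By (B1), $n_{k-1}=n_{k+1}$, the link $(k-1,k+1)$ is a factor, and $k$ is covered only by links. In \eqref{list}, the total flow at distance at least $3$ from such a node is smaller than $n_k$. So some $(k,k\pm2)$ is a factor. After renumbering, (B3) applies, and by (B1) no other factor covers the nodes $1,\dots,4$. The flows are $1212$ or $12121$. This is the third instance of (9).

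\emph{An exotic arc, on nodes $1,2$.} Suppose that all factors vanish on its middle. If the flow across it is $2$, we are in case (7). If it is $1$, the remaining flows are $2$ or $21$. They are covered by classical roots, for the same reasons as in case (8). This is case (6).

Otherwise the middle is a line, and another factor covers exactly one of the two nodes, say $2$. By (B2), it is the arc on $2,3$ or the link $(0,2)$. We get three consecutive isotropic nodes whose two outer roots have sum zero in $\fa$, by (A3) or by the linear relation of the link. So every factor has equal flows at the two nodes next to this triple. The link joining those two nodes is excluded by (B2). This is the first instance of (9).

\emph{Non-degenerate links and classical roots.} Isotropic nodes are now covered only by links, the situation of (B3) does not occur, and there are at most five nodes.

Suppose that an exotic $(i,i+2)$ is a factor. By (B1) and (B2), the nodes $i-1$ and $i+3$ can be covered only by $(i-1,i+3)$. Then $i+1$ is covered only by $\alpha_{i+1}$ or $2\alpha_{i+1}$, and we have a nest.

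Suppose there is no such factor. An exotic $(1,4)$ cannot occur in a support of five nodes, where $n_4=2$ would require a second link through $4$. So either the support has four nodes and $(1,4)$ is a factor, or it has five and $(1,5)$ is a factor. By (B2), the inner factors are a classical arc in the first case, and $(2,4)$ with a center in the second. This is case (5).
\end{proof}

\section{Computations of cohomology}\label{appC}

\subsection{Plateaus}
Let $e(\gamma)$ be the least number of roots of $\g$ with sum $\gamma$.

\begin{lemma}\label{plateau}
{\rm(i)} If $H^1(C)_\gamma\ne0$, then either $\gamma$ has no plateau and $e(\gamma)\le2$, or it has exactly one and $e(\gamma)=1$.

{\rm(ii)} If $H^2(C)_\gamma\ne0$, then either $\gamma$ has no plateau and $e(\gamma)\le3$, or it has exactly one and $e(\gamma)\le2$. If the flow across the plateau is $2$, the plateau is a line.
\end{lemma}

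\begin{proof}
The module $\g/\h^\circ$ is an extension of $\fu=(\fu^-)^*$ by $\fa$, split over $\fl$. So we may treat these two coefficient modules separately.

A $q$-cochain with values in $\fa$ is a tensor in $q$ copies of $\fu$, which we call edges. One with values in $\fu$ has $q+1$ edges, one of them marked. The differential breaks an edge at an intermediate block. When the marked edge is broken, either half may carry the mark. Counting edges gives the bounds on $e(\gamma)$ when there is no plateau.

On a plateau $V_c$, a cochain of weight $\gamma$ is $\gl(V_c)$-invariant. By \cite{Se}, it is a sum of contractions of incoming with outgoing edges. These contractions are linearly independent for at most two pairs, unless there are two pairs and $V_c$ is a line. So cochains are sums of products of paths whose interior vertices are plateaus and whose ends are not. Let $\tilde C$ be the complex in which such products are taken to be independent.

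Filter $\tilde C$ by the number of paths. The graded differential breaks edges only at plateaus, and it acts on each path separately. Consider a path passing over $k\ge1$ plateaus. If it is unmarked, its complex is the $k$-th tensor power of an acyclic complex.

If it is marked, number its possible vertices $0,\dots,k+1$, and filter by the position $(a,b)$ of the marked edge. The pieces with $a>1$ or $b<k$ are acyclic. For $k=1$, what remains is $(0,2)\to(0,1)\oplus(1,2)$, which has one class, with two edges. For $k\ge2$, what remains is
$$(0,k+1)\to(0,k)\oplus(1,k+1)\to(1,k),$$
which is exact.

So if $\gamma$ has a plateau and $H^q(\tilde C)_\gamma\ne0$, there is exactly one plateau and only the marked path crosses it. Moreover there are $q$ paths, whence $e(\gamma)\le q$.

The surjection $\tilde C\to C$ is bijective on cochains with at most three edges. With four edges, its kernel is spanned by cochains all of whose edges meet one plateau, which is a line. This requires $e(\gamma)=2$ and flow $2$ across that line. If there is a second plateau, breaking an edge there is injective on such cochains. The kernel then contains no cocycle, and $H^2(C)_\gamma=H^2(\tilde C)_\gamma=0$.
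\end{proof}

\begin{proof}[Proof of Proposition~\ref{obstruction}]
The weight $\gamma$ vanishes on mixed blocks. So $e(\gamma)$ is the sum of the increases in its sequence of flows, and plateaus correspond to equal consecutive flows. The list enumerates the sequences allowed by Lemma~\ref{plateau}(ii).
\end{proof}

\subsection{Degree one}

\begin{proof}[Proof of Proposition~\ref{tangent}]
Let $\phi\in D^1$ be a cocycle of weight $\gamma$ which is not a coboundary.

Suppose first that $\phi$ vanishes on $\fl_{\bar1}$, so that $\phi\in C^1$. At most two edges meet a given block. In such tensors, $\fsl(V_c)$ has invariants of non-zero weight only if $V_c$ is a line or a plane. By Lemma~\ref{plateau}(i), the flows are among the following.

\emph{Flow $1$.} Since $\gamma$ is even, it is classical.

\emph{Flows $11$.} The weight is an arc. The scalars $a,b$ are arbitrary, and they determine the component in $\fa$. The coboundaries are given by $a+b=0$.

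\emph{Flows $1+1$.} Both nodes are isotropic. The only condition comes from $[f_i,f_j]=0$, and it reads $t_{ij}\bar\alpha_j+t_{ji}\bar\alpha_i=0$.

\emph{Flow $2$.} The two blocks have opposite parities, and $\phi(y)$ is a multiple of $y^*$. The condition is $[y,y^*]\in\s$. For two lines or two planes it means $\bar\gamma=0$. For a plane $P$ and a line it always holds, since $[y,y^*]\in\fsl(P)$.

\emph{Flows $12$, or $121$ with even outer nodes.} On the odd root vectors, $\phi$ commutes with $f_\alpha$ for each even node $\alpha$, and $(\gamma,\alpha)=0$. So it is invariant under the corresponding $\fsl_2$, and it is the tensor of the previous case, with a pair of lines in place of a plane. On three lines, the elements $[y,y^*]$ span $\fsl_2\not\subset\h^\circ$, so $\phi=0$. On four vectors we get a quartic root, with the condition $\bar\gamma=0$.

\emph{Flows $121$ with isotropic outer nodes.} The cocycle is determined by $\phi(E_{32})=zE_{14}$. If $\alpha_2$ is even, the relation $[f_2,[f_2,f_1]]=0$ gives $2zE_{34}=0$. If $\alpha_2$ is isotropic, (S1) shows that the only condition is $\bar\gamma=0$.

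Suppose now that $\phi(x)\ne0$ for an odd root vector $x$ of a block $V_c$. Then $\phi(x)$ is a multiple of an odd $E_{ab}\in\fu$, of weight $\beta$. The restriction of $\gamma\in\Xi$ to each block is a multiple of the supertrace, and it is non-zero on $V_c$. So either $V_c$ has dimension $1|1$ and $\beta$ joins two lines, or $V_c$ has dimension $3$ and $\beta$ joins it to a line.

By symmetry, let $v_a$ span a line. Suppose that $v_k$ lies in a block other than $V_c$, strictly between the blocks of $v_a$ and $v_b$. Then $[x,E_{ka}]=0$ and $\phi(E_{ka})=0$. The cocycle condition gives $E_{kb}\in\h^\circ$, which is false. So there is no such block.

In the same way, $[x,E_{ba}]=0$ and $\phi(E_{ba})=0$ give $\bar\beta=0$, and hence $\bar\gamma=0$. Thus $\gamma$ is a twisted root. Finally $C^1_\gamma=0$, so $\phi$ is determined by its restriction to $\fl_{\bar1}$.
\end{proof}

\end{document}
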